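\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem*{thrm}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\nch}{\overline{\mathrm{ch}}}
\newcommand{\Res}{\operatorname{Res}}
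\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\vir}{\mathrm{vir}}

\title{Bloch's conjecture for surfaces in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the transcendental Chow motive of a smooth projective surface in characteristic $p$ vanishes whenever its second crystalline cohomology is isoclinic. In particular, Bloch's conjecture on zero-cycles holds in positive characteristic. We do so by constructing Donaldson invariants, with values in Chow groups of powers of the surface, for the family of gerbes parametrised by the unipotent part of the Brauer group. In the chambers attached to two fibrations these invariants satisfy a recursion, which is incompatible with wall-crossing unless the transcendental motive is zero.
\end{abstract}

\tableofcontents

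\section*{Introduction}\addcontentsline{toc}{section}{Introduction}

A basic reason for constructing $p$-adic cohomology theories, such as the one built by Lazda and P\'al over Laurent series fields \cite{LP1,LP2}, is that the slopes of Frobenius are expected to control algebraic cycles. We prove this expectation for surfaces with the simplest Newton polygon. Call a smooth projective surface \emph{supersingular} if its second crystalline (equivalently, rigid) cohomology is purely of slope $1$. Let $t_2(X)$ denote the transcendental part of the rational Chow motive of a surface $X$, as in \cite{KMP}.

\begin{thrm}[\ref{main}] Let $X$ be a smooth connected projective surface over an algebraically closed field $k$ of characteristic $p>0$. The following are equivalent.
\begin{enumerate}
\item $X$ is supersingular.
\item The Picard number $\rho(X)$ equals $b_2(X)$.
\item For every algebraically closed field $\Omega\supset k$, the Albanese map identifies the integral Chow group of zero-cycles of degree zero on $X_\Omega$ with $\mathrm{Alb}_X(\Omega)$.
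\item $t_2(X)=0$.
\end{enumerate}
\end{thrm}

Bloch proved that (3) implies (2), and the converse is his conjecture \cite[Lecture 1]{Bl}. We prove directly that (1) implies (4). It follows that supersingular surfaces have finite dimensional motives, and that over finite fields they satisfy the conjectures of Tate and Parshin (Corollary \ref{finitefields}).

Over $\mathbb C$, condition (2) says that $p_g=0$, and Bloch's conjecture was recently proved in \cite{OAI} by virtual localisation on Quot schemes. The idea of obtaining relations in the Chow groups of powers of $X$ from localisation comes from that work, although we use none of its results. In characteristic $p$ a supersingular surface can have arbitrarily large $p_g$, and then $H^2(X,\cO_X)$ gives a trivial factor in the obstruction theory which kills the terms one wants to see. The conclusion was known for special classes, such as unirational surfaces and supersingular abelian, Fermat and K3 surfaces \cite{Fa}. In the last case the implication from (1) to (2) is Artin's conjecture \cite{Ar,Ma,Ch,MP}.

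We cancel the trivial factor by moving in a family. As Artin observed for K3 surfaces, and as Bragg and Lieblich developed in \cite{BL}, a supersingular surface carries algebraic families of $\mu_N$-gerbes, with $N$ a power of $p$. Their parameter space has exactly the dimension required, but it is affine. In \S\ref{s1} we show that at infinity the gerbes degenerate to orders with purely inseparable centre. In \S\S\ref{s2}--\ref{s3} we use this to find a characteristic class which removes all contributions from infinity, so that we can integrate over moduli of twisted sheaves of rank $N$.

We then compare the chambers attached to two fibrations of $X$, as G\"ottsche and Zagier did in rank two \cite{GZ}. In \S\ref{s4} we show that the invariants occurring on the walls are non-zero if $t_2(X)\neq0$. In \S\ref{s5} we prove a finiteness property in each chamber, analogous to the finite type property of Donaldson invariants \cite{Mu}. In \S\ref{s6} we show that these two facts contradict each other.

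\section{Compactifying the unipotent Brauer group}\label{s1}

Throughout, $k$ is algebraically closed of characteristic $p>0$, and $\Omega$ denotes an algebraically closed extension of $k$. Except in Theorem \ref{main} and its corollary, $X/k$ is a connected supersingular surface, $H$ is a very ample divisor, and $q=\dim\Pic X$. Chow groups have rational coefficients. Supersingularity and $t_2(X)$ are birational invariants. After blowing up the base points of two general pencils, we may therefore assume that $X$ has two fibrations over $\mathbb P^1$, with smooth connected fibres $f_1,f_2$ such that $f_1\cdot f_2>0$, and a line bundle $L$ with $L\cdot f_1=L\cdot f_2=1$. We fix a point $x\in f_1\cap f_2$.

For $N$ a power of $p$, the flat cohomology functor $\underline H^2(X,\mu_N)$ is an affine algebraic group \cite{BO}. For large $N$ its dimension is the domino number $T^{0,2}$ of $X$ \cite[IV.3]{IR}. Since $H^2$ has no slopes less than $1$, Crew's formula \cite{Cr} says that this number is
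$$ g:=\chi(\cO_X)-1+q; $$
see also \cite{Ya}. Fix such an $N\geq p^2$, and let $G$ be the reduced identity component of $\underline H^2(X,\mu_N)$.

Higher cohomology classes of finite flat commutative group schemes are killed by finite covers \cite{Bh}. By the Leray spectral sequence, there is thus a finite surjection $U_0\to G$, with $U_0$ integral, such that the universal class comes from a $\mu_N$-gerbe on $X\times U_0$ which is trivial on each $f_i\times U_0$. We fix the gerbe and the trivialisations. A \emph{twisted sheaf} is a coherent sheaf of weight one on a base change of this gerbe. It has a rational Chern character, and if its rank is $N$ then its determinant is an ordinary line bundle. By Gabber's theorem there is a twisted vector bundle $\cV$ on $X\times U_0$, of rank $d$ say. The functor
$$\cE\longmapsto\cF=\cV^\vee\otimes\cE$$
identifies twisted sheaves with modules over $\cA_0=\mathcal End(\cV^\vee)$.

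\begin{defn} An $\Omega(X)$-algebra is \emph{good} if it is a matrix algebra over a division algebra whose dimension over $\Omega(X)$ is a power of $p$, and whose centre is purely inseparable over $\Omega(X)$.
\end{defn}

\begin{theo}\label{model} There are a smooth projective variety $\overline U$, an open subset $U$ with an alteration $U\to U_0$, and a coherent algebra $\cA$ on $X\times\overline U$ extending the pullback of $\cA_0$, with the following property. For every $b\in\overline U(\Omega)$, the sheaf $\cA$ is free at the generic point of $X_b$, and $\cA_b\otimes\Omega(X)$ is good. Its centre has degree $p^{2\sigma}$, where $\sigma\geq1$ if $b\notin U$.
\end{theo}

We first work at a single valuation. If $\Omega$ has a valuation trivial on $k$, with residue field $\kappa$, then $F=\Omega(X)$ has a Gauss valuation with the same value group and with residue field $\kappa(X)$. The next lemma is a non-commutative analogue of the Grauert--Remmert stability theorem.

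\begin{lem}\label{stability} If the valuation has finite rank, then every good $F$-algebra $A$ contains a finite free $\cO_F$-order with good reduction.
\end{lem}

\begin{proof} For a composite of two valuations, take an order for the coarser one, and then the preimage of an order in its reduction. So we may assume the rank is one. Orders then correspond to orders over the completion $\hat F$, and we may assume that $\Omega$ is complete.

Monomials in a $p$-basis form an orthonormal basis of $F^{1/p^i}$ over $F$, so the centre of $A$ remains a field over $\hat F$. Write $A\otimes\hat F=M_s(D)$ with $D$ a division algebra. The absolute value extends to $D$. The value group is divisible, so it does not grow, and hence the centre of the residue algebra $\overline D$ is purely inseparable over $\kappa(X)$ by \cite[Proposition 1.7]{JW}. Give $A$ the maximum norm on matrix entries. Its reduction is $\overline A=M_s(\overline D)$, and it suffices to show that
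$$\dim_{\kappa(X)}\overline A\geq\dim_FA,$$
for then the unit ball is the required order.

Choose a coherent order $\mathcal B\subset A$ on $X_\Omega$, and set $V_m=H^0(\mathcal B(mH))\subset A$. Every finite dimensional $\Omega$-subspace of $\hat F$ is isometric to a subspace of some $H^0(X,\cO(m'H))\otimes\Omega$, and so has an orthonormal basis. Applying $N_{D/\hat F}$ to the matrix entries, we see that the norm on $V_m$ has the form $\max_i|P_i|^{1/e}$, for finitely many forms $P_i$ of degree $e$ with no common zero except $0$. The unit ball is thus affinoid, and by the maximum principle every linear form attains its norm. Splitting off one vector at a time gives an orthonormal basis of $V_m$. Its reduction $\overline V_m\subset\overline A$ therefore has dimension
$$\dim V_m=\tfrac12(\dim_FA)\,m^2H^2+O(m).$$

The $i$th coefficient of the characteristic polynomial of an element of the unit ball of $V_m$ is a section of $\cO(imH)$ of norm at most $1$. Hence reduced traces of elements of $\overline V_m$ are sections of $\cO(mH)$ on the normalisation of $X_\kappa$ in the centre of $\overline A$. Some $\overline V_{m_0}$ contains a basis $(e_i)$ of $\overline A$ over its centre, and the injection $y\mapsto(\mathrm{Trd}(ye_i))_i$ gives $\dim\overline V_m\leq\frac12(\dim\overline A)\,m^2H^2+O(m)$. This proves the inequality.
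\end{proof}

\begin{proof}[Proof of Theorem \ref{model}] Consider the projective models of finite extensions of $k(U_0)$ which dominate a fixed compactification of $U_0$, and in each write $U$ for the preimage of $U_0$. For an open subset $V$ of a model, a \emph{simple order over $V$} will mean a locally free order in the generic fibre of $\cA_0$, defined on a fibrewise dense open subset of $X\times V$, which is simple at the generic point of every geometric fibre $X_b$.

This simplicity is an open condition on $b$. Indeed, it passes to generisations, because two-sided ideals specialise, and it spreads out from the generic point of any subvariety. By Lemma \ref{stability} and quasi-compactness of the Riemann--Zariski space, some model has a finite open cover $V_0=U,V_1,\ldots$ with a simple order over each $V_i$, the first being $\cA_0$.

Any two simple orders $\Lambda,\Lambda'$ over $V$ become conjugate on a larger model. To see this, note that $\Lambda\Lambda'$ is free over each Gauss valuation ring, so on a larger model it is free at the generic point of every fibre. At each geometric such point it is then free of rank one over the simple algebra given by $\Lambda$, by counting dimensions. Let $\mathcal H$ be sufficiently ample, and let $y$ be the quotient of general sections of $\Lambda\Lambda'\otimes\mathcal H$ and of $\mathcal H$. Failure to generate along a whole fibre has codimension greater than $g$ in the space of sections, so $\Lambda\Lambda'=\Lambda y$ on a fibrewise dense open set. Thus $\Lambda'\subset y^{-1}\Lambda y$. By simplicity this inclusion is injective on fibres, so it is an equality.

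Conjugating the orders over $V_1,V_2,\ldots$ in turn, we glue them to a simple order over a whole model $\overline U$, which we may take to be smooth by de Jong's theorem. Its fibres are good, by conjugacy with the orders of Lemma \ref{stability}. Extend it to a coherent lattice on $X\times\overline U$, and let $\cA$ be the left order of this lattice. The degree of the centre is a power of $p$, and is a square because $d^2$ is.

Finally, suppose that $\sigma=0$ at some $b\notin U$. Choose a discrete valuation ring $R$ mapping to $\overline U$, with closed point over $b$ and generic point over $U$. The Brauer class on the generic fibre of $X_R$ is unramified in codimension one, so it extends to $X_R$ by purity \cite{Ce}. Since line bundles also extend, so does the class of the $\mu_N$-gerbe. We obtain an $R$-point of $G$, which contradicts the properness of $U\to G$.
\end{proof}

We will need estimates which are uniform in $b$, and these come from the following.

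\begin{prop}\label{uniform} There are finitely many varieties $B$, quasi-finite over $\overline U$ and jointly surjective, each equipped with the following data.
\begin{enumerate}
\item A relative curve $C\subset X\times B$, a smooth projective family of surfaces $X'\to B$, and a morphism $X'\to X\times B$. Outside $C$ this morphism is finite, flat and radicial, and $\cA_B$ is an Azumaya algebra over $X'$.
\item An $\cA_B$-module $\cP$, locally free on $X\times B$, and a map $\cP^{\oplus s}\to\cA_B/\mathrm{torsion}$ which is bijective outside $C$, such that $\cP_b$ is generically simple for every geometric point $b$.
\end{enumerate}
\end{prop}

\begin{proof} Use Noetherian induction. The data exist at the geometric generic point of a subvariety of $\overline U$, and everything spreads out except perhaps the simplicity of $\cP_b$. Period equals index for function fields of surfaces over algebraically closed fields (\cite{dJ}; see \cite{Li,SdJ} for period divisible by $p$). It therefore suffices to show that a Brauer class of order $p$ on the function field of the geometric generic fibre of $X'$ remains non-zero over a dense open subset of $B$.

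Such a class is represented by a rational $1$-form $\omega$. It vanishes at $b$ exactly when $\omega_b=\vartheta-\mathsf C\vartheta$ for a closed rational $1$-form $\vartheta$, where $\mathsf C$ is the Cartier operator \cite[\S9.2]{GS}. Since $\mathsf C$ lowers pole orders greater than one, $\vartheta$ has bounded poles along the poles of $\omega_b$. Elsewhere it has logarithmic poles with residues in $\mathbb F_p$, and we are free to add a form $d\log y$.

Pullbacks from $X$ and exceptional curves span a subgroup of finite index in $\mathrm{NS}(X'_b)$, with intersection form independent of $b$ after shrinking $B$. So every class in $\Pic(X'_b)/p$ is represented by a divisor from a bounded family, and we may take all the poles of $\vartheta$ to have bounded degree. The set of $b$ at which the class vanishes is therefore constructible, and it omits the generic point.
\end{proof}

\section{Zero-cycles attached to modules over orders}\label{s2}

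For $z\in\CH_0(X_\Omega)$, let $\nu(z)$ be the least transcendence degree over $k$ of an algebraically closed subfield $\Omega_0\subset\Omega$ such that $z$ is the sum of a class defined over $\Omega_0$ and a class supported on a curve defined over $k$. For a sheaf $\cF$, put $\nu(\cF)=\nu(\ch_2\cF)$. This is subadditive in exact sequences, and is unchanged by twisting with a line bundle from $X$. It does not increase under specialisation in a flat family, as one sees by restricting a valuation to $\Omega_0$.

A \emph{module} will be a non-zero torsion-free coherent $\cA_b$-module $\cF$ of rank at most $dN$, for some $b\in\overline U(\Omega)$. We also allow ordinary sheaves, for which we take $d=1$. Put
$$ r=\frac{\rk\cF}{d},\qquad \delta=\frac{c_1(\cF)}{\rk\cF},\qquad \Delta=\frac{c_1(\cF)^2-2\rk(\cF)\,\ch_2(\cF)}{d^2}\in\Q .$$
We call $r$ the \emph{reduced rank} and $\delta\cdot H/\sqrt{H^2}$ the \emph{slope}. The integer $r$ is a multiple of $r_0=r(\cP_b)$, which is divisible by $p^\sigma$. If $\cF=\cV^\vee\otimes\cE$, then $\Delta$ differs by a bounded amount from the usual discriminant of $\cE$.

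Unless Gieseker's name is attached, (semi)stability means slope (semi)stability, tested on submodules, and taken with respect to $H$ if no other class is named. Nef classes are assumed non-zero. Implied constants never depend on $b$ or on the module.

For a filtration of $\cF$ whose quotients $\cF_i$ are modules, put $\xi_i=\delta(\cF_i)-\delta(\cF)$. Then
\begin{equation}\label{add}
\Sigma:=\sum_i\frac{\Delta_i}{r_i}=\frac{\Delta}{r}+\sum_ir_i\xi_i^2 ,
\end{equation}
and by the Hodge index theorem $\xi_i^2$ is at most the square of the difference of slopes.

\begin{theo}\label{bound} Suppose that each $\cF_i$ is semistable for some nef class and has $r_i\leq s$. Then $\Delta_i\geq-O(1)$, and
$$\nu(\cF)\leq s\Sigma+O\bigl(\sqrt{1+|\Sigma|}\bigr).$$
\end{theo}

For $b\in U$ this follows from the usual bound for the dimension of a moduli space. At infinity the algebra may be singular, and we argue with sections instead, in the spirit of O'Grady \cite{OG}.

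\begin{proof} Suppose that a module is semistable for a nef class $H_1$ but not for $H$. By Grothendieck's lemma, its saturated $H$-destabilising submodules have only finitely many numerical first Chern classes. So the module is strictly semistable for some class on the segment from $H_1$ to $H$. The corresponding $\xi_i$ are orthogonal to that class, and hence $\xi_i^2\leq0$. Repeating this, we may refine the filtration, without increasing $\Sigma$, until every $\cF_i$ is $H$-semistable.

The underlying sheaf of a semistable module has bounded instability \cite[Lemma 3.3]{Si}, so $\Delta_i\geq-O(1)$ by Langer's form of Bogomolov's inequality \cite{La1}. It now suffices to prove that $\nu(\cF)\leq\Delta+O(\sqrt{1+|\Delta|})$ for semistable $\cF$, which we do by induction on $r$.

Twist $\cF$ so that $\delta$ lies in a fixed bounded set. Then
$$\chi(\cF(mH))=\tfrac d2\bigl(rm^2H^2-\Delta/r\bigr)+O(m+1),$$
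and $H^2(\cF(mH))=0$ once $m$ exceeds a constant. A non-zero section gives an injection $\cP_b(-mH)\to\cF$. We therefore have such an injection for which the slopes differ by at most $a=\sqrt{|\Delta|}/r+O(1)$.

Suppose first that $r=r_0$. The cokernel $\cG$ is zero or pure of dimension one. Outside $C_b$ it is a module over an Azumaya algebra of degree $d/p^\sigma$ on $X'_b$, so its cycle there is $(d/p^\sigma)C'$ for an effective divisor $C'$. Take the closure of $C'$, and let $H'$ be the pullback of $H$ to $X'_b$. Since $H'^2=p^{2\sigma}H^2$, we have
$$C'\cdot H'\leq ra\sqrt{H'^2}.$$
Let $\Gamma$ be the reduced preimage of a general member of $|H|$; it is an integral curve, numerically proportional to $H'$. Restricting repeatedly to $\Gamma$ gives
$$h^0(C')\leq\sum_{i\geq0}\max(0,C'\cdot\Gamma-i\Gamma^2+1)\leq\tfrac12r^2a^2+O(a).$$
So $C'$ is defined over a field of transcendence degree at most $\frac12r^2a^2+O(a)$. By adjunction and the Hodge index theorem, the sum of the geometric genera of its components satisfies the same bound. Now $\ch_2(\cG)$ comes from the Picard varieties of the normalisations of these components and of those of $C_b$. As $C_b$ and $\cP_b$ lie in bounded families, $\nu(\cF)\leq r^2a^2+O(a)$, as required.

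If $r>r_0$, filter $\cF$ by the saturation of $\cP_b(-mH)$, followed by the Harder--Narasimhan filtration of the quotient, refined to have stable factors. Measure slopes $\mu_i$ relative to $\cF$. The first piece has slope in $[-a,0]$, and the others have $\mu_i\geq0$ and $\sum r_i\mu_i\leq r_0a$. If there is just one other piece, we take $s=r-r_0$ and find
$$s\Sigma\leq(r-r_0)\Bigl(r+r_0+\frac{r_0^2}{r-r_0}\Bigr)a^2=r^2a^2 .$$
Otherwise we may take $s=r-2r_0$, and
\begin{equation}\label{gap}
s\Sigma\leq(r-2r_0)(r+2r_0)a^2 .
\end{equation}
In both cases the induction hypothesis completes the proof.
\end{proof}

\section{Integrals with values in the transcendental motive}\label{s3}

Recall from \cite{KMP} that $t_2(X)=(X,\pi)$ for a symmetric projector $\pi\in\CH^2(X\times X)$ of trace $b_2-\rho\geq0$, which kills $\CH^{\leq1}(Z\times X)$ for every smooth projective $Z$. Let $\widetilde\cR_n$ be the space of symmetric elements of $\pi^{\otimes n}\CH^n(X^n)$. The symmetrised exterior product makes $\widetilde\cR=\bigoplus_n\widetilde\cR_n$ a commutative ring. Let $\cR$ be its quotient by the nilradical, and let $Q\in\cR_2$ be the class of $\pi$.

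\begin{lem}\label{ring} \begin{enumerate}
\item If $t_2(X)\neq0$, then no power of $Q$ is zero.
\item A cycle on $X^n$ has zero image in $\cR_n$ if it is algebraically trivial, or if it is supported on $D\times X^{n-1}$ for a curve $D$.
\end{enumerate}
\end{lem}

\begin{proof} Up to a positive factor, the $m$th power of $\pi$ in $\widetilde\cR$ is the sum $Q_m$, over all perfect matchings of $\{1,\ldots,2m\}$, of the corresponding products of copies of $\pi$. Contracting the last two factors with the diagonal sends $Q_m$ to $(b_2-\rho+2m-2)Q_{m-1}$. Thus $Q_m=0$ implies $\pi=Q_1=0$, which gives (1).

Algebraically trivial cycles are smash-nilpotent \cite{Vo}. For the last claim, normalise $D$ and decompose its motive. The fundamental class of $D$ is killed by $\pi$, and the class of a point becomes algebraically trivial. The $m$th power of the remaining part factors through $\mathrm{Sym}^mh^1(D)$, which is zero for $m\gg0$ \cite{Ki}.
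\end{proof}

From now on $n$ is a sufficiently large even integer, and implied constants do not depend on it. A sheaf, or a point of a family, is \emph{negligible} if it has $\nu<n$. A subvariety is negligible if its generic point is, and then so are all its points.

Let $\cF$ be a flat family of sheaves on $X$ over a smooth projective variety $Z$, and put $\Gamma=\pi\,\ch_2(\cF)\in\CH^2(Z\times X)$. Writing $\Gamma_1,\ldots,\Gamma_n$ for its pullbacks to $Z\times X^n$, define
$$\int:\CH_n(Z)\to\cR_n,\qquad\int\gamma=\mathrm{pr}_{X^n*}(\gamma\cdot\Gamma_1\cdots\Gamma_n),$$
and extend this by zero to other dimensions. Since $\pi$ kills divisors, $\Gamma$ depends only on the class of $\ch_2(\cF)$ in $\CH_0(X_{k(Z)})$. By Lemma \ref{ring}, the integral depends only on this class modulo classes supported on curves defined over $k$, and it factors through algebraic equivalence. It vanishes on a negligible $n$-dimensional subvariety, because on an alteration of that subvariety we may take $\Gamma$ to be pulled back from a variety of dimension less than $n$.

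We now explain how to integrate over the non-proper base $U$. We only consider modules of reduced rank $N$ with
$$\Delta\leq\Delta_0:=\frac{N}{N-1}\,n+C_1\sqrt n,$$
where the constant $C_1$ will be chosen in \S\ref{s6}. Theorem \ref{bound} shows that
\begin{equation}\label{small}
\text{if } r_i\leq N-2\text{ for all } i \text{ and }\Sigma\leq\Delta_0/N,\text{ then }\cF\text{ is negligible},
\end{equation}
for any filtration as in that theorem.

\begin{lem}\label{allstable} Suppose that such a module lies over $b\notin U$, is not negligible, and is semistable for some nef class. Then it is stable for every nef class.
\end{lem}

\begin{proof} Otherwise it is strictly semistable for some nef class, as in the proof of Theorem \ref{bound}. The factors have reduced rank divisible by $p$, hence at most $N-2$, and (\ref{small}) applies.
\end{proof}

For a family $\cF$ of such modules, let $[\cF_x]$ be the $K$-theory class of its derived restriction to $x$. The rational $K$-theory class $[\cF_x]/pd$ has rank $N/p$. We set
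$$\theta=c_{N/p+1}\Bigl(\frac1{pd}[\cF_x]\Bigr),\qquad j=\Bigl\lceil\frac p{2N}\Bigl(\frac n{N-1}+n^{2/3}\Bigr)\Bigr\rceil .$$
The class $\theta$ is unchanged by twisting $\cF$ with a line bundle from the base. We will show that $\theta^j$ kills everything at infinity. The proof uses flags of sheaves at one point, as in Negu\c t's work \cite{Ne}, together with Spitzer's identity.

\begin{lem}\label{length} Let $\cE$ be a flat family of torsion-free sheaves of rank $r$ on a smooth family of surfaces over a quasi-projective variety $Z$, and let $x$ be a section with trivial normal bundle. Then $c_{mr+1}(m[\cE_x])\cap[Z]$ is supported on the locus where the fibre of $\cE$ has colength at least $m$ at $x$ in its double dual.
\end{lem}

\begin{proof} We build a projective tower $Z_m\to\cdots\to Z_0=Z$, with torsion-free families $\cE_i$ on $Z_i$, starting from $\cE_0=\cE$. Represent the derived fibre of $\cE_i$ at $x$ by a map of vector bundles $A_i\to B_i$. By the Koszul resolution, a line $L_{i+1}\subset A_i$ killed by this map gives a non-split, hence torsion-free, extension
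$$0\to\cE_i\to\cE_{i+1}\to x_*L_{i+1}\to0 .$$
Let $Z_{i+1}\subset\mathbb P(A_i)$ be the space of such lines. Put $B'_0=B_0$, and for $i\geq1$ let $B_i'$ be the kernel of the surjection $B_i\to L_i$; it contains the image of $A_i$. Then $Z_{i+1}$ is the zero locus of a section of $L_{i+1}^{-1}\otimes B_i'$. The localised Euler classes of these sections define a cycle on $Z_m$, whose image in $Z$ has the required support. We compute this image.

The class of the derived fibre at $x$ is the same for all the $\cE_i$. Put $Y(z)=\sum_lc_l(\cE_x)z^{r-l}$ and $z_i=-c_1(L_i)$. For a Laurent series in $z^{-1}$, write $(\cdot)_+$ for its polynomial part and $\Res$ for its coefficient of $z^{-1}$. For $i\geq1$, pushing forward from $Z_{i+1}$ to $Z_i$ sends a polynomial $F(z_{i+1})$ to
$$\Res\frac{F(z)Y(z)}{z-z_i}=(FY)_+(z_i),$$
while for $i=0$ it gives $\Res FY$. Our class is therefore $\Res Y\phi_{m-1}$, where $\phi_0=1$ and $\phi_{i+1}=(Y\phi_i)_+$.

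The series $\phi=\sum t^i\phi_i$ is determined by $((1-tY)\phi)_+=1$. So $\phi=\exp(-\ell_+)$, where $\ell=\log(1-tY)$, and
$$\Res\, tY\phi=-\Res\exp(\ell-\ell_+)=-\Res\ell=\sum_m\frac{t^m}m\Res Y^m .$$
Since $\Res Y^m=c_{mr+1}(m[\cE_x])$, the lemma follows.
\end{proof}

\begin{prop}\label{infinity} Let $\cF$ be a flat family of $\cA$-modules with $r=N$ and $\Delta\leq\Delta_0$, over a smooth projective $Z\to\overline U$. Let $\partial\subset Z$ be a closed subset, each point of which is either negligible, or stable and over $\overline U\setminus U$. Then $\int\theta^j\cap\gamma=0$ for every cycle $\gamma$ on $\partial$.
\end{prop}

\begin{proof} Let $W\subset\partial$ be a non-negligible subvariety. Up to algebraic equivalence, we may compute $\theta$ at a general point $x'\in X(k)$. Remove from $W$ the negligible closed set where $\cF$ is not stable. Shrink the image of $W$ in $\overline U$ and pass to a finite cover of it. By Proposition \ref{uniform}, we may then assume that, \'etale locally around $x'$, the family $\cF$ is a sum of $d/p^\sigma$ copies of a torsion-free family $\cE'$ of rank $N/p^\sigma$ on $X'$. The fibre of $X'$ over $x'$ is one point of length $p^{2\sigma}$, so
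$$\frac1{pd}[\cF_{x'}]=p^{\sigma-1}[\cE'_{x'}].$$
Apply Lemma \ref{length} with $m=p^{\sigma-1}$. It shows that $\theta\cap[W]$ is algebraically equivalent to a combination of subvarieties of $W$ of three kinds: negligible ones, ones with smaller image in $\overline U$, and ones on which $\cF$ has colength at least $d/p$ at $x'$.

Colength at a fixed point is upper semicontinuous. After $j$ steps, the generic module on any remaining non-negligible subvariety therefore has colength at least $d/p$ at $j-g$ distinct points of $X(k)$. Replace it by its double dual near these points. The result is stable, has the same $\nu$, and has
$$\Delta\leq\Delta_0-\frac{2N}{p}(j-g)\leq n-n^{2/3}+O(\sqrt n).$$
By Theorem \ref{bound} it is negligible. So only negligible subvarieties remain.
\end{proof}

\begin{defn} Let $Y\to U$ be a separated stack of finite type with finite stabilisers, carrying a family of modules with $r=N$ and $\Delta\leq\Delta_0$. (The family need only be defined on a gerbe over $Y$.) A \emph{chart} consists of a smooth projective $\overline Z\to\overline U$, a dense open $Z$ with a proper map to $Y$, and a flat family of $\cA$-modules over $\overline Z$ extending the given one up to twist. We require every point of $\overline Z\setminus Z$ to be either negligible, or stable and over $\overline U\setminus U$. We call $Y$ \emph{almost proper} if every integral closed substack is the image of a generically finite chart.
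\end{defn}

By Proposition \ref{infinity}, the functional $\gamma\mapsto\int\theta^j\cap\gamma$ factors through $\CH_*(Z)$. It does not depend on the extension of the family. Indeed, stable limits are unique, so two extensions agree up to twist outside a negligible closed set, and the two classes $\theta$ differ by a cycle supported there. Any two charts with the same image are dominated by a third. So for almost proper $Y$ we obtain a functional
$$I:\CH_*(Y)\to\cR_n ,$$
compatible with proper pushforward. For a quasi-smooth derived $Y$ we put $I_Y(\Phi)=I(\Phi\cap[Y]^\vir)$; see \cite{Kh} for virtual classes and pullbacks.

If every point of each $\overline Z\setminus Z$ is negligible, then $\theta^j$ is not needed and the rank may be arbitrary. In that case we write $\int_Y\Phi$ for the resulting integral of $\Phi\cap[Y]^\vir$.

Examples arise as follows. For a polarisation and a rational twisting class, Gieseker semistable $\cA$-modules with fixed invariants have a moduli space $\overline M$ over $\overline U$, constructed as a GIT quotient (\cite[Theorem 4.7]{Si}, \cite[Theorem 1.1]{La2}). Twisting amounts to replacing $\cA$ by a Morita equivalent algebra. Since $\cA$ is coherent, $\overline M$ is projective, by Langton's argument.

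Suppose that $Y$ parametrises such modules and is proper over a locally closed $M^\circ\subset\overline M$, and that all other points in the closure of $M^\circ$ are negligible or lie over $\overline U\setminus U$. Then $Y$ is almost proper. To obtain a chart, take an alteration $\overline Z$ mapping to $\overline M$, use the universal family over the stable locus, and extend it by flattening. The remaining boundary points are negligible by Lemma \ref{allstable}, since $\ch_2$ of a flat limit is independent of the limit chosen.

\section{Non-vanishing of Donaldson invariants}\label{s4}

For a family $\cE$ of positive rank put $\nch(\cE)=\ch(\cE)\exp(-c_1(\cE_x)/\rk\cE)$. A \emph{tautological class} is a polynomial in the generators
$$\mathrm{pr}_*\bigl(\gamma\cdot\nch_{i_1}(\cE)\cdots\nch_{i_l}(\cE)\bigr),\qquad\gamma\in\CH^*(X),$$
where $\mathrm{pr}$ is the projection along $X$. For a pair of families we allow factors from both.

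In this section all sheaves are untwisted. For a numerical class $w$ of rank $r<N$, let $M(w)$ be the derived moduli space of stable sheaves of class $w$ with a fixed determinant. It is quasi-smooth of virtual dimension $\Delta(w)+O(1)$, because the trace $\mathrm{Ext}^2(\cE,\cE)\to H^2(\cO_X)$ is surjective in every characteristic. The dimension of $\mathrm{Ext}^2(\cE,\cE)$ is bounded, since the instability of $\cE^\vee\otimes\cE$ is bounded \cite{La1}. So the actual dimension is also at most $\Delta(w)+O(1)$. If $\Delta(w)=n+O(\sqrt n)$, then strictly semistable sheaves are negligible by Theorem \ref{bound}, and $\int_{M(w)}$ is defined.

\begin{theo}\label{nonzero} For each $1\leq r<N$ there are a class $w$ of rank $r$ with $\Delta(w)=n+O(\sqrt n)$, and a tautological class $\Psi$, such that $\int_{M(w)}\Psi=Q^{n/2}$ for every choice of determinant.
\end{theo}

For $r=1$ take the Hilbert scheme of $n/2$ points. We may compute on $X^{n/2}$, where the integral is a sum over the ways of assigning the $n$ factors $\Gamma_i$ to the $n/2$ points. A term vanishes if some point is not used. It also vanishes if some point is used only once, because $\pi[X]=0$. The remaining terms give a positive multiple of $Q^{n/2}$.

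Now suppose that $w',\Psi'$ have been found in rank $r-1$, and twist so that $c_1(w')$ is bounded. Put
$$m=\Bigl\lfloor\frac{\sqrt n}{(r-1)\sqrt{H^2}}\Bigr\rfloor-C_2,\qquad w=w'+[\cO(-mH)],\qquad e=-\chi(w',\cO(-mH)),$$
for a constant $C_2$. By Riemann--Roch we can make $e$ exceed any prescribed multiple of $\sqrt n$ by choosing $C_2$ large. By (\ref{add}) we have $\Delta(w)=n+O(\sqrt n)$. We compare two compactifications of the space $S^\circ$ of extensions
$$0\to\cO(-mH)\to\cE\to\cG\to0,\qquad\cE\in M(w),\quad\cG\in M(w').$$
Let $S\to M(w)$ be the virtual projective bundle of lines in $H^0(\cE(mH))$. Let $S'\to M(w')$ be that of lines in $\mathrm{Ext}^1(\cG,\cO(-mH))$, which has relative virtual dimension $e-1$. Both are quasi-smooth, since $H^2(\cE(mH))$ and $\mathrm{Hom}(\cG,\cO(-mH))$ vanish, and both contain $S^\circ$ as an open derived subspace.

\begin{lem}\label{bad} There are a constant $\kappa_0$ and an integer $l=O(\sqrt n)$, independent of $C_2$, with the following property for large $n$. At a non-negligible point of $S\setminus S^\circ$ (resp.\ $S'\setminus S^\circ$), the sheaf $\cE$ has a canonical torsion-free subsheaf (resp.\ quotient) $\cE_1$ of rank one, with stable quotient (resp.\ kernel) $\cE_2$. The map $\cO(-mH)\to\cE_1$ vanishes on a divisor $D$ with $0<D\cdot H\leq\kappa_0$. The triple $(D,\cE_1,\cE_2)$ is defined over a field of transcendence degree less than $n+l$.
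\end{lem}

\begin{proof} Measure slopes relative to $\cE$, and let $-a$ be the slope of $\cO(-mH)$. Then $r^2a^2=n+O(\sqrt n)$.

On $S$, let $\cE_1$ be the saturation of $\cO(-mH)$. If the quotient is not stable, then $\cE$ is negligible by (\ref{gap}).

On $S'$, refine the Harder--Narasimhan filtration of $\cE$ to have stable factors. There are at least two, with slopes in $[-a,a/(r-1)]$, so $\sum r_i\xi_i^2\leq ra^2/(r-1)$. If all have rank at most $r-2$, then Theorem \ref{bound} gives $\nu(\cE)\leq\frac{r-2}{r-1}n+O(\sqrt n)$. If $r\geq3$ and there are two, the first of rank one, it gives $\nu(\cE)\leq(r^2-r+1)a^2+O(\sqrt n)$. Both cases are negligible, so the factors are a subsheaf $\cE_2$ and a rank one quotient $\cE_1$. The map $\cO(-mH)\to\cE_1$ is non-zero, because $\cG$ is stable.

In both cases $D\neq0$: otherwise the point lies in $S^\circ$, or the extension splits. Put $\kappa=D\cdot H$ and $\xi=-mH-\delta(\cE)$. Since $\cE_1$ has slope at most zero, $D^2\leq a\kappa/\sqrt{H^2}$. Hence
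$$(\xi+D)^2-\xi^2\leq-a\kappa/\sqrt{H^2}+O(\kappa).$$
By (\ref{add}) this gives $\Delta(\cE_1)+\Delta(\cE_2)\leq\Delta(w')-\epsilon\kappa\sqrt n$, with $\epsilon>0$ independent of $C_2$. The pair $(\cE_1,\cE_2)$ depends on at most $\Delta(\cE_1)+\Delta(\cE_2)+O(1)$ parameters, and this number must be at least $n$. Both remaining claims follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonzero}] Normalise the universal family on $S$ and on $S'$ so that $\cO(-mH)$ is constant, and put $[\cG]=[\cE]-[\cO(-mH)]$. On both spaces define
$$\zeta=\frac{c_1(\cG_x)}{r-1},\qquad\eta=\mathrm{pr}_*(H\cdot\nch_2\cG),\qquad\Xi=\prod_{\kappa=1}^{\kappa_0}(\eta+\kappa\zeta)^l .$$
We claim that $\Xi\cap[W]$ is represented by negligible subvarieties, for every subvariety $W$ of $S\setminus S^\circ$ or of $S'\setminus S^\circ$.

Suppose $W$ is not negligible, and let $\kappa$ be the generic value of $D\cdot H$ on it. A smooth alteration $Z$ of $W$ maps to a projective variety $B$ with $\dim B<n+l$, carrying flat families $(D,\cE_1,\cE_2)$ which generically give those of Lemma \ref{bad}. We may arrange that $\cE_2$ on $B$ is given by its stable limit wherever one exists. Generically on $Z$ we have
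$$[\cG]=[\cE_1/\cO(-mH)]+[\cE_2].$$
The first term has rank zero and first Chern class $D$, and is pulled back from $B$. The second is pulled back up to twist. Expanding $\nch_2(\cG)$ shows that $\eta+\kappa\zeta$ is pulled back from $B$ on the open set where this description holds.

The computation remains valid at the generic point of every non-negligible divisor of $Z$ with the same value of $\kappa$. There, the limit of $\cE_2$ as a quotient or subsheaf of $\cE$ is stable modulo sheaves of finite length. So it agrees, up to twist, with the family from $B$ outside codimension three in $X\times Z$, and this does not affect $\ch_1$ or $\ch_2$.

Thus $\eta+\kappa\zeta$ is a divisor class from $B$, plus divisors which are negligible or have a different value of $\kappa$. The $l$th power of a divisor class from $B$ is supported over a subset of dimension less than $n$, and so is negligible. Finally, $\kappa$ can only increase under specialisation on $S$, and can only decrease on $S'$. The claim follows by induction on $\kappa$.

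Choose $C_2$ so that $e>2l\kappa_0$, and put $\Phi=\Xi\,\zeta^{e-1-2l\kappa_0}\,\Psi'(\cG)$. Then
$$\int_S\Xi\Phi=\int_{S'}\Xi\Phi .$$
To see this, represent $[S^\circ]^\vir$ by a cycle. By the claim, we may replace both virtual classes by the closures of this cycle. On a common chart, the two versions of $\Phi$ differ by a cycle outside $S^\circ$, which is killed by $\Xi$. The two versions of $\Xi$ also differ by such a cycle, which is killed by $\Phi$.

Now $\zeta$ is the relative hyperplane class of $S'\to M(w')$, up to sign and a class from the base, while $\eta$ comes from the base. So the right hand side is $\pm\int_{M(w')}\Psi'=\pm Q^{n/2}$. By the projective bundle formula and Grothendieck--Riemann--Roch, the left hand side is the integral over $M(w)$ of a tautological class which does not depend on the determinant.
\end{proof}

\section{Finiteness along a fibration}\label{s5}

Let $\fM^i_c$ be the derived stack of torsion-free twisted sheaves of rank $N$ on the fibres of $X\times U\to U$ which are stable for the nef class $f_i$, have $c_2=c\in\Z$, and are equipped with an isomorphism $\det\cE\cong L$. It is quasi-smooth, of virtual dimension $\Delta+O(1)$.

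Since $L\cdot f_i=1$, every subsheaf of smaller rank has $\xi\cdot f_i\neq0$. If a sheaf is strictly semistable for $H+sf_i$, then the Hodge index theorem gives $\xi^2\leq-\epsilon s$ for a fixed $\epsilon>0$. On the other hand (\ref{add}) and Theorem \ref{bound} bound $\xi^2$ below in terms of $\Delta$. So for $s\gg0$, stability for $f_i$ is equivalent both to stability and to semistability for $H+sf_i$. Thus $\fM_c^i$ is almost proper when $\Delta\leq\Delta_0$, and we write $I^i_c$ for the integral over it.

Put $u=\ch_2(\cE_x)$. A tautological class has \emph{length at most $s$} if it is a polynomial of degree at most $s$ in the generators, whose coefficients are polynomials in the classes $\ch_l(\cE_x)$. We let a variable $\Lambda$ act by $I^i_c(\Lambda\Phi)=I^i_{c-1}(\Phi)$.

\begin{theo}\label{finite} There is a polynomial $P\in\Q[u,\Lambda]$, independent of $n$, with $P\equiv u^m$ modulo $\Lambda$ for some $m$, such that
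$$I^i_c(P^{s+1}\Phi)=0$$
for $i=1,2$, all $c$ with $\Delta\leq\Delta_0$, and all tautological $\Phi$ of length at most $s$.
\end{theo}

It suffices to treat one fibre $f=f_i$, and then to multiply the two polynomials. We start with a statement about the curve $f$ alone.

Let $\cC$ be the smooth stack of coherent sheaves $E$ on $f$ of rank $N$ and degree $1$. For numerical classes $A=(r_A,d_A)$ and $B=(r_B,d_B)$ with sum $(N,1)$, let $\cC_A,\cC_B$ be the corresponding stacks. Let $\cC_{A,B}$ be the stack of exact sequences $0\to A\to E\to B\to0$. It is a vector bundle stack over $\cC_A\times\cC_B$, and is proper over $\cC$. In each codimension, the Chow groups of these stacks are computed on sufficiently large quasi-compact open substacks.

For $\psi\in\CH^*(\cC_A\times\cC_B)$, let $\psi^+$ and $\psi^-$ be the classes on $\cC$ obtained by pulling back to $\cC_{A,B}$ and to $\cC_{B,A}$ respectively, and pushing forward. By Riemann--Roch, the codimension of $\psi^-$ is less than that of $\psi^+$ by $2h$, where
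$$h=r_Bd_A-r_Ad_B.$$
Let $J\subset\CH^*(\cC)[\lambda]$ be the $\Q[\lambda]$-span of the multiples of $c_1(E_x)$ and of the elements $\psi^+-\lambda^h\psi^-$ with $h>0$. By the projection formula, $J$ is stable under multiplication by $u=\ch_2(E_x)$.

\begin{lem}\label{CH} There is a homogeneous polynomial $P(u,\lambda)\in\Q[u,\lambda^N]$, monic in $u$, such that $P\phi\in J$ for all $\phi\in\CH^*(\cC)$.
\end{lem}

\begin{proof} Define $J$ in the same way on $\cC\times S$, for every smooth projective $S$. These submodules are preserved by correspondences in $S$. The semistable locus of $\cC$ is $M\times B\mathbb G_m$, with $M$ smooth and projective. Let $\delta\in\CH^*(\cC\times M)$ extend the diagonal of $M$.

Any $\phi\in\CH^*(\cC\times S)$ agrees on the semistable locus, modulo $c_1(E_x)$, with $\gamma\circ\delta$ for some $\gamma\in\CH^*(M\times S)$. The unstable locus is covered by the $\cC_{A,B}$ with $h>0$, so a class supported on it is a sum of classes $\psi^+$. Replacing each by $\lambda^h\psi^-$ lowers the codimension. By induction,
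$$\phi\equiv\gamma(\lambda)\circ\delta\pmod J$$
for some $\gamma(\lambda)\in\CH^*(M\times S)[\lambda]$. In particular $u\delta\equiv\Gamma(\lambda)\circ\delta$, where $\Gamma(\lambda)=\sum_h\lambda^h\Gamma_h$ and $\Gamma_h$ is a self-correspondence of $M$ of degree $2-2h$. Hence $u^l\phi\equiv\gamma(\lambda)\circ\Gamma(\lambda)^l\circ\delta$ for all $l$.

The motive of $M$ lies in the tensor category generated by that of $f$ \cite{dB}, so it is finite dimensional. Numerically trivial elements of the ring of correspondences $\CH^*(M\times M)$ are therefore nilpotent \cite{Ki}, \cite[\S9.1]{AK}; here we apply that result in the category of motives with ungraded correspondences. So $P_0(\Gamma(1))=0$ for some monic $P_0\in\Q[z]$. Rescaling by the grading gives $P_0(\Gamma(\lambda)/\lambda)=0$. Take $P$ to be the product of $(\omega\lambda)^{\deg P_0}P_0(u/\omega\lambda)$ over the complex $N$th roots of unity $\omega$.
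\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}] We temporarily allow the determinants $L(-bf)$ with $0\leq b<N$. The resulting stacks $\fM(t)$ are indexed by $t=Nc+(N-1)b\in\Z$, and their discriminant is $2t$ plus a constant. Restriction to $f$ gives maps $\fM(t)\to\cC$, under which $c_1(E_x)$ pulls back to zero. Write $I_{(t)}$ for the integral over $\fM(t)$, and let $\lambda$ lower $t$ by one, so that $\Lambda=\lambda^N$.

Let $\iota:f\to X$ be the inclusion, and suppose $h>0$. Given $\cE\in\fM(t)$ and a quotient $\iota^*\cE\to B$, put $\cE'=\ker(\cE\to\iota_*B)$. After twisting by $\cO(f)$ if necessary, $\cE'$ lies in $\fM(t-h)$. Since $f$ has trivial normal bundle, the triangle $\cE'\to\cE\to\iota_*B$ is determined equally by $\iota^*\cE\to B$ and by a map $B\to\iota^*\cE'$. The sheaf $\cE$ is torsion-free exactly when $\cE'$ is torsion-free and this last map is injective. This gives an equivalence of derived stacks
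$$\mathfrak H:=\fM(t)\times_\cC\cC_{A,B}\;\cong\;\fM(t-h)\times_\cC\cC_{B,A}.$$

The two families on $\mathfrak H$ define the same functional $I$. Indeed, take a chart for $\cF=\cV^\vee\otimes\cE$. After an alteration the quotient supported on $f$ extends flatly, and we let $\cF'$ be the kernel. It has the same $\nu$, the same $\int$ and the same $\theta$ as $\cF$, and it is $f$-stable wherever $\cF$ is. By Lemma \ref{allstable} it is a chart for the second family.

Each tautological generator for $\cE$ differs from the one for the sheaf in $\fM(t-h)$ by a class pulled back from $\cC_A\times\cC_B$, and the classes $\ch_l(\cE_x)$ do not change. Push $\psi\Phi\cap[\mathfrak H]^\vir$ forward in the two ways. For $\Phi$ of length at most $s$, this expresses
$$I_{(t)}\bigl((\psi^+-\lambda^h\psi^-)\Phi\bigr)$$
as a sum of terms $I_{(t-h)}(\phi'\Phi')$, with $\phi'\in\CH^*(\cC)$ and $\Phi'$ of length less than $s$. There are no such terms if $s=0$. The expression is compatible with multiplication by $u$ and by $\lambda^N$. Since $P\phi\in J$, induction on $s$ gives $I_{(t)}(P^{s+1}\phi\Phi)=0$ for all $\phi$. Take $\phi=1$.
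\end{proof}

\section{Wall-crossing and Bloch's conjecture}\label{s6}

Put $r=N-1$. A \emph{wall type} for $c$ is a decomposition $\tau=(v_1,v_2)$ of the numerical class of rank $N$, determinant $L$ and $c_2=c$ into classes of ranks $1$ and $r$, such that $\xi=c_1(v_1)-L/N$ has $(\xi\cdot f_1)(\xi\cdot f_2)<0$. In particular $\xi^2<0$. Let $F_\tau$ be the derived moduli space of triples $(b,\cE_1,\cE_2)$, where $b\in U$, the $\cE_i$ are stable twisted sheaves of class $v_i$ on $X_b$, and $\det\cE_1\otimes\det\cE_2\cong L$. It is quasi-smooth, of virtual dimension $\Delta_1+\Delta_2+O(1)$.

A twisted sheaf of rank one exists only over the finite image of $\Pic(X)/N$ in $\underline H^2(X,\mu_N)$. So $F_\tau$ lies over a finite subset of $U_0$, and $\cV$ is locally constant on it. If $\cE_2$ is strictly semistable for some polarisation, then $\cE_1\oplus\cE_2$ is negligible by (\ref{small}). Hence $\int_{F_\tau}$ is defined, and does not depend on the polarisation used for $\cE_2$.

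We evaluate tautological classes of rank $N$ sheaves on $F_\tau$ by the substitution
\begin{equation}\label{subst}
\ch(\cE)=e^{ry}\,\nch(\cE_1)+e^{-y}\,\nch(\cE_2),
\end{equation}
where $y$ is a variable of codimension one. The \emph{order} of a Laurent series in $y^{-1}$ is the least codimension of a non-zero coefficient. We write $O_l$ for terms of order at least $l$.

\begin{prop}\label{wall} If $\Delta\leq\Delta_0$ and $\Phi$ is tautological, then
$$I^1_c(\Phi)-I^2_c(\Phi)=\sum_\tau\Res_y\int_{F_\tau}\theta^j\,\Phi\,E_\tau .$$
Here $E_\tau$ is a homogeneous Laurent series of degree $\mathrm{vdim}\,F_\tau-\mathrm{vdim}\,\fM^1_c-1$. Its coefficients are tautological in $(\cE_1,\cE_2)$, and its term of order zero is a non-zero rational multiple of a power of $y$.
\end{prop}

\begin{proof} We use master spaces, following Thaddeus and Mochizuki \cite{Mo}. Join $H+sf_1$ to $H+sf_2$, for $s\gg0$, by a segment. It meets finitely many walls. Every class $\xi$ defining one of them has $(\xi\cdot f_1)(\xi\cdot f_2)<0$. As in Matsuki--Wentworth \cite{MW}, cross each wall by using Gieseker stability twisted by $t(f_2-f_1)$, as $t$ runs over $\Q$. This has finitely many critical values, and each wall type with $F_\tau$ non-negligible is critical exactly once along the whole path.

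At a critical value, let $\fM^\circ$ be the stack of Gieseker semistable twisted sheaves over $U$, rigidified by scalars, which are either slope stable or have two slope stable factors, of ranks $1$ and $r$. It is the preimage of an open subset $M^\circ$ of the GIT quotient with determinant $L$, and its complement is negligible by (\ref{small}). Its polystable objects which are not stable are sums $\cE_1\oplus\cE_2$ of the critical wall types.

The line bundle $\mathcal N=(\det R\Gamma(f_1,\cE|_{f_1}))^{\otimes N}$ descends to $\fM^\circ$. The stabiliser $\mathbb G_m$ of $\cE_1\oplus\cE_2$ acts on it with weight $N\xi\cdot f_1$. This integer is prime to $p$, and its sign determines on which side of the critical value $\cE_1$ destabilises.

Form $\mathbb M$ from $\mathbb P(\cO\oplus\mathcal N)$ by removing from one of the two sections the sheaves which are unstable on one side, and from the other those which are unstable on the other side. With the appropriate choice of sections, the Hilbert--Mumford criterion identifies $\mathbb M$ with a relative GIT quotient without strictly semistable points. So $\mathbb M$ is a quasi-smooth Deligne--Mumford stack, proper over $M^\circ$. It is therefore almost proper, as are the finite dimensional approximations to its Borel construction for the scaling action of $\mathbb G_m$. Thus $I$ extends to equivariant Chow groups, with values polynomial in the equivariant parameter.

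The fixed loci are the two adjacent moduli spaces, with negligible closed subsets removed, and finite gerbes over the critical $F_\tau$. The first two have normal line bundles of opposite weights. On the others the equivariant Chern character is (\ref{subst}), where $y$ is a non-zero multiple of the equivariant parameter plus a divisor class. Their virtual normal bundle is
$$R\mathrm{Hom}(\cE_1,\cE_2)[1]\oplus R\mathrm{Hom}(\cE_2,\cE_1)[1].$$
By Grothendieck--Riemann--Roch its inverse Euler class has the form stated for $E_\tau$. Apply virtual localisation, which holds for quasi-smooth Deligne--Mumford stacks over any field \cite{AKLPR}, and take the residue in the equivariant parameter. Summing over the critical values gives the formula.
\end{proof}

Call $\tau$ \emph{active} if $\int_{F_\tau}\Psi\neq0$ for some class $\Psi$ tautological in $(\cE_1,\cE_2)$. The next lemma is where the equality $\dim U=\chi(\cO_X)-1+q$, and so supersingularity, is used.

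\begin{lem}\label{active} If $t_2(X)\neq0$ and $C_1$ is large enough, there is an active wall type with $\Delta\leq\Delta_0$.
\end{lem}

\begin{proof} Take $w$ and $\Psi$ from Theorem \ref{nonzero} in rank $r$, with $c_1(w)$ bounded. Let $v_2$ be a twist of $w$ by a multiple of $f_1-f_2$, and let $v_1$ be the class of a line bundle with $c_1(v_1)=L-c_1(v_2)$. A bounded multiple suffices to make this a wall type. Then $\Delta=\frac Nr\Delta(w)+O(1)$ by (\ref{add}), which fixes our choice of $C_1$.

Let $\mathcal Z$ be the derived space of pairs $(b,\cL)$, where $\cL$ is a twisted line bundle of class $v_1$ on $X_b$. It is quasi-smooth over $U$, of relative virtual dimension $1-\chi(\cO_X)$, so its virtual dimension is $q$. It is pulled back from the analogous space over $U_0$. That space is non-empty, since $0\in G$, and is a finite union of torsors under $\Pic^0X$. It thus has the expected dimension $q$, and its virtual class is a positive combination of its components. So the image of $[\mathcal Z]^\vir$ under $\cL\mapsto L\otimes\cL^{-N}$ is a non-zero effective combination of components of $\Pic X$.

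The sheaf $\cE_2\otimes\cL^{-1}$ is untwisted, with determinant $L\otimes\cL^{-N}$ and class a twist of $w$. Hence $F_\tau\to\mathcal Z$ is a base change of the determinant map from the derived moduli space of such sheaves. The tautological class $\Theta=-\mathrm{pr}_*(H\cdot\nch_1(\cL)^2)$ is pulled back from an ample class on $\Pic X$. Therefore $\Theta^q\cap[F_\tau]^\vir$ pushes forward to a combination of classes $[M(w)]^\vir$, for various determinants, with positive total coefficient. Evaluating $\Psi$ on the appropriate twist of $\cE_2\otimes\cL^{-1}$, we find that $\int_{F_\tau}\Theta^q\Psi$ is a positive multiple of $Q^{n/2}$. This is non-zero by Lemma \ref{ring}.
\end{proof}

\begin{theo}\label{main} For a smooth connected projective surface $X$ over $k$, the following are equivalent:
\begin{enumerate}
\item $X$ is supersingular;
\item $\rho(X)=b_2(X)$;
\item the integral Albanese kernel of $X_\Omega$ vanishes for every $\Omega$;
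\item $t_2(X)=0$.
\end{enumerate}
\end{theo}

\begin{proof} The equivalence of (3) and (4) follows from \cite{KMP} and Rojtman's torsion theorem \cite{Mi2}. Condition (4) implies (2), since $\pi$ has trace $b_2-\rho$, and (2) clearly implies (1). So suppose that $X$ is supersingular and that $t_2(X)\neq0$.

Let $c$ be the least integer admitting an active wall type, which exists by Lemma \ref{active} and the lower bound on discriminants. By Proposition \ref{wall}, the functionals $I^1_{c'}$ and $I^2_{c'}$ agree on tautological classes for every $c'<c$. Theorem \ref{finite} then gives
\begin{equation}\label{agree}
I^1_c(u^{b}\Phi)=I^2_c(u^{b}\Phi)\quad\text{if $\Phi$ has length at most $s$ and } b\geq m(s+1).
\end{equation}
We contradict this by constructing a class which sees exactly one wall type.

For an active $\tau$, put $e_\tau=\mathrm{vdim}\,F_\tau-n\geq0$. We have
$$\frac\Delta N=\Delta_1+\frac{\Delta_2}r-\frac Nr\xi^2,\qquad\Delta_1+\Delta_2=n+e_\tau+O(1).$$
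Hence $\Delta\geq\frac Nrn-O(1)$, and both $e_\tau$ and $|\xi^2|$ are $O(\sqrt n)$. The numbers $\xi\cdot f_i$ have opposite signs and absolute value at least $1/N$, and the orthogonal complement of $f_1,f_2$ is negative definite. So the coordinates of $\xi$ are $O(\sqrt n)$. Choose an active $\tau_0$ with $e=e_{\tau_0}$ maximal, and a tautological $\Psi$ of codimension $e$ with $\int_{F_{\tau_0}}\Psi\neq0$.

We lift $\Psi$ to rank $N$. Put $u_3=\ch_3(\cE_x)$. Under (\ref{subst}),
$$u=\frac{r^2+r}2y^2+O_2,\qquad u_3=\frac{r^3-r}6y^3+O_2,\qquad\tilde y:=\frac{3u_3}{(r-1)u}=y+O_2 .$$
For a polynomial $F(z)=\sum F_lz^l$, put $F[\cE]=\sum F_l\,l!\,\ch_l(\cE)$. For $F=(z+\tilde y)^i(z-r\tilde y)^{i+1}$ we get, on every $X\times F_\tau$,
$$F[\cE]=(-Ny)^{i+1}\,i!\,\nch_i(\cE_2)+O_{i+1}.$$
Exchanging the two exponents similarly isolates $\nch_i(\cE_1)$. Now multiply, push forward along $X$, homogenise with powers of $\tilde y$, and clear denominators with powers of $u$. We obtain a tautological class in $\cE$, of codimension and length $O(\sqrt n)$, which evaluates on every $F_\tau$ to a power of $y$ times $\Psi$, plus $O_{e+1}$.

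In the same way we lift the numbers $c_1(v_1)\cdot D-\kappa$, where $D$ runs through a basis of $\mathrm{NS}(X)_\Q$. Here $\kappa$ runs through the $O(\sqrt n)$ values of $c_1(v_1)\cdot D$ which occur on active types but not on $\tau_0$. Let $\Phi_0$ be the product of all these lifts with the lift of $\Psi$. It has codimension and length $O(\sqrt n)$.

On $F_{\tau_0}$, the class $\Phi_0$ is a non-zero multiple of a power of $y$ times $\Psi$, plus $O_{e+1}$. On any other active $F_\tau$ it has order greater than $e_\tau$. Indeed, if $\xi$ is different then the order exceeds $e\geq e_\tau$. If $\xi$ is the same then the order is at least $e$, and $e_\tau<e$, because $\xi$ and $e_\tau$ determine $\tau$.

The term of order zero in $\theta$ is
$$\Res_z\bigl((z+ry)(z-y)^r\bigr)^{1/p}=\binom{1/p}{N/p+1}(Ny)^{N/p+1},$$
which is non-zero. Moreover, since $N>p$, the codimension available for insertions in $I^i_c$ grows linearly in $n$:
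$$\mathrm{vdim}\,\fM^1_c-n-j\Bigl(\frac Np+1\Bigr)\geq\frac{N-p}{2N(N-1)}\,n-O(n^{2/3}).$$
Choose $b$ and $b'\in\{0,1\}$ so that $u^bu_3^{b'}\Phi_0$ has exactly the codimension on the left. In Proposition \ref{wall} only $\tau_0$ then contributes, and
$$(I^1_c-I^2_c)(u^bu_3^{b'}\Phi_0)\in\Q^\times\cdot\int_{F_{\tau_0}}\Psi$$
is non-zero. But $b$ grows linearly in $n$, whereas $u_3^{b'}\Phi_0$ has length $O(\sqrt n)$ and $m$ is independent of $n$. For large $n$ this contradicts (\ref{agree}).
\end{proof}

\begin{cor}\label{finitefields} \begin{enumerate}
\item The Chow motive of a supersingular surface over $k$ is finite dimensional in the sense of Kimura. If $b_1=0$, it is a sum of Tate motives.
\item Let $X$ be a smooth projective geometrically connected surface over a finite field, and suppose that it is supersingular. Then $K_i(X)\otimes\Q=0$ for all $i>0$, the Tate conjecture holds for $X$, and $\mathrm{Br}(X)$ is finite.
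\end{enumerate}
\end{cor}

\begin{proof} The complement of $t_2(X)$ in the motive of $X$ is a sum of Tate motives and of twists of direct summands of the motive of a curve \cite{KMP}. The latter vanish if $b_1=0$. This gives (1). In (2), the same decomposition holds over a finite extension of the ground field. The first claim therefore follows from the theorems of Quillen and Harder \cite{Ha} that the higher $K$-groups of finite fields, and of smooth projective curves over them, are torsion. The second follows from $\rho=b_2$, and implies the third by \cite{Mi1}.
\end{proof}

\end{document}
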